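\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H^+}
\newcommand{\II}{\mathcal I^+}
\newcommand{\WW}{\mathfrak W}
\newcommand{\pr}{\partial}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\textbf{Boundedness and sharp decay of waves on extremal Kerr--Newman black holes in the full range of rotation}}
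\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of the scalar wave equation are uniformly bounded and decay on every extremal Kerr--Newman black hole, extremal Kerr included, with no symmetry assumption. For smooth data, $r\psi$ decays uniformly in the exterior like $\tau^{-1}$ if $|a|\le M/2$, and like $\tau^{-1/2}$ if $M/2<|a|\le M$. Both rates are optimal for generic data. We also obtain boundedness of the non-degenerate energy and weighted integrated decay, with a loss of derivatives, and we deduce horizon instabilities in the whole family. The proof rests on an explicit bound for superradiant amplification which stays finite at the superradiant threshold.
\end{abstract}

\tableofcontents

\section{Introduction}

The scalar wave equation
\begin{equation}\label{wave}
\Box_{\mathbf g}\psi=0
\end{equation}
is the first test of the stability of a black hole. We study it on the Kerr--Newman spacetimes whose mass $M$, rotation parameter $a$ and charge $e$ satisfy $a^2+e^2=M^2$. These extremal black holes form a family that runs from extremal Reissner--Nordstr\"om ($a=0$) to extremal Kerr ($|a|=M$).

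On an extremal horizon there is no redshift, and transversal derivatives of $\psi$ can grow \cite{A15}. When $a\ne0$ this is coupled to superradiance, and when $|a|$ is large it is also coupled to trapping. Fang, Giorgi and Wan \cite{FGW} recently proved boundedness and the decay rate $|r\psi|\les\tau^{-(1-\delta)/2}$ under the assumption $|a|\ll M$. We remove this assumption and find the optimal rate for every $a$.

\begin{theorem}[Main theorem, informal version of the results of Section \ref{s:main}]\label{t:intro}
Let $a^2+e^2=M^2$, with no restriction on $a$. Let $\psi$ solve \eqref{wave}, with data for $r\psi$ that are smooth up to the event horizon and null infinity. Then $\psi$ has uniformly bounded non-degenerate energy and satisfies integrated local energy decay, with $(r-M)^{-p}$ and $r^p$ weights for all $p\in(0,2)$. On $r\ge M$,
\[
|\psi|\les\frac{\DD}{r\,\tau}\quad\text{if }|a|\le\frac M2,\qquad\qquad
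|\psi|\les\frac{\DD}{r\,\tau^{1/2}}\quad\text{if }\frac M2<|a|\le M,
\]
where $\tau$ is a hyperboloidal time function and $\DD$ is a Sobolev norm of the data.

For each $a$ and generic data, this rate cannot be improved and second transversal derivatives blow up along the horizon. If $|a|>M/2$, the first transversal derivative is already generically unbounded.
\end{theorem}

\begin{remark}[Loss of derivatives]
All our estimates, including those for the energy, lose a finite number of derivatives, which we have not optimized. For $|a|\ll M$, the weighted energy inequality of \cite{FGW} has no such loss and allows rougher data. We do not recover that feature.
\end{remark}

\subsection{Previous results}

For subextremal Kerr, boundedness and decay are due to Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}. The extremal theory starts with Aretakis, who treated extremal Reissner--Nordstr\"om \cite{A11} and axisymmetric waves on extremal Kerr \cite{A12}, and who found the horizon conservation law \cite{A15}. The sharp rate $\tau^{-1}$ for $a=0$ is due to Angelopoulos, Aretakis and Gajic \cite{AAG}.

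Outside axisymmetry, the closest results besides \cite{FGW} are those of Gajic \cite{G23}. For a fixed azimuthal mode $|m|\ge2$ on extremal Kerr, and assuming a global integrability property of the solution, he derived precise asymptotics. The rates are $\tau^{-1/2}$ on the horizon and $\tau^{-1}$ away from it, and the first transversal derivative grows like $\tau^{1/2}$. The horizon rates had been predicted in \cite{CGZ}; see also \cite{GZ}, and \cite{ZM} for the dependence of the near-horizon spectrum on $a$ in Kerr--Newman. In \cite{G26} Gajic proves unconditional estimates for the related problem of a charged field on extremal Reissner--Nordstr\"om. He announces there further work on fixed azimuthal modes on extremal Kerr, and lists the sum over all modes as open. Pointwise boundedness of general solutions on extremal Kerr is also stated as an open problem in \cite{AKU}.

Our main tool comes from the theory of mode stability, which goes back to Whiting \cite{W} and, on the real axis, to Shlapentokh-Rothman \cite{SR}. Teixeira da Costa \cite{TdC} found the integral transform suited to extremal Kerr. She proved mode stability away from the two threshold frequencies, with bounds on compact frequency sets that avoid them. We use her transform. For subextremal Kerr, the Whiting transform has recently been recast as a Fourier transform by Petersen and Vasy \cite{PV}, and in physical space by He and Klainerman \cite{HK}. Deducing decay from conormal regularity of a conjugated resolvent is a known strategy, used for instance by Hintz \cite{H}.

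\subsection{Sketch of the proof}

\subsubsection*{Amplification and the Green's function}
In the variable $y=\log(r-M)$, the radial equation is $u''+Qu=0$, and $Q$ has a single minimum at all real frequencies. Since we allow polynomial losses in frequency, a monotone energy then bounds any solution by its amplitudes at the two ends. No finer analysis of trapping is needed. What remains is to bound superradiant amplification, uniformly up to the threshold and polynomially in the frequency. The transformed equation of \cite{TdC} is usually studied on a half-line. We also follow it on the finite interval between its two regular singular points. There its potential is positive and has a single maximum, which gives the explicit bound of Lemma \ref{l:amp}.

\subsubsection*{Causality}
Estimates at real frequencies produce a solution of the inhomogeneous equation, and we must show that it is the forward one. We truncate in angular momentum and apply the Phragm\'en--Lindel\"of principle at the thresholds. No integrability of $\psi$ is assumed.

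\subsubsection*{The two decay rates}
Near the superradiant threshold, $Q$ is almost constant on a long interval. If $|a|\le M/2$ this constant is negative for every mode, the interval is a barrier, and the decay rate is $\tau^{-1}$. If $|a|>M/2$ it is positive for some modes. These cross the interval freely and decay only like $\tau^{-1/2}$ on the horizon.

\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{s:prelim} sets up coordinates and separates the equation.
\item Section \ref{s:main} states the main theorem and its applications.
\item Section \ref{s:green} bounds the radial Green's function.
\item Section \ref{s:res} proves weighted resolvent estimates.
\item Section \ref{s:proof} proves the main theorem and the sharpness of the rate $\tau^{-1/2}$.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

We scale so that $M=1$ and $|a|\le1$. Functions may be complex-valued.

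\subsection{Extremal Kerr--Newman spacetime}

Put $x=r-1$ and $|q|^2=r^2+a^2\cos^2\theta$. In Boyer--Lindquist coordinates,
\begin{equation}\label{box}
|q|^2\Box_{\mathbf g}=\pr_x x^2\pr_x-x^{-2}\big((r^2+a^2)\pr_t+a\pr_\phi\big)^2+\Delta_{\Sp}+2a\pr_t\pr_\phi+a^2\sin^2\theta\,\pr_t^2 .
\end{equation}
The level sets of $t$ are Cauchy hypersurfaces of the open exterior $\{x>0\}$. We use the coordinates $(\tau,\si,\theta,\varphi)$, where
\[
\si=\frac xr,\qquad \mu=\si(1-\si),\qquad \tau=t-x-\frac{1+a^2}{x}+2\log\mu,\qquad \varphi=\phi-\frac ax .
\]
Note that $\tau<t$. With the tortoise coordinate $r_*=x+2\log x-(1+a^2)/x$ we have
\[
\tau=(t+r_*)-2x-4\log r=(t-r_*)-2(1+a^2)/x+4\log\si .
\]
So the chart is regular at the event horizon $\HH=\{\si=0\}$ and at null infinity $\II=\{\si=1\}$. On $\HH$, the ingoing Eddington--Finkelstein derivative $\pr_r$ equals $\pr_\si-6\pr_\tau$.

\subsection{The wave equation}

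Let $\Psi=r\psi$ and $\PP\Psi=r|q|^2\Box_{\mathbf g}\psi$. For a time frequency $\om$ and an azimuthal number $m$, put
\[
k=(1+a^2)\om-am,\qquad \om_m=\frac{am}{1+a^2}.
\]
The \emph{thresholds} are $\om=0$ and $\om=\om_m$; the latter is where $k=0$. On functions proportional to $e^{-i\om\tau+im\varphi}$, the operator $\PP$ acts as
\begin{gather}
P(\om)=\pr_\si\mu^2\pr_\si+2ib\,\pr_\si+i(\pr_\si b)+c-2\mu-A(\om),\label{P}\\
b=\om\si^2-k(1-\si)^2+2\om(2\si-1)\mu,\qquad c=4\om(k+2\om\si)(3-2\si),\notag\\
A(\om)=-\Delta_{\Sp}-2am\om+a^2\om^2\sin^2\theta.\notag
\end{gather}
We write $P_\la$ for \eqref{P} with $A(\om)$ replaced by a number $\la$. To check \eqref{P}, let
\begin{gather*}
y=\log x,\qquad \Theta=\om x+k/x-2\om\log\mu,\\
W=\om e^y+2\om+ke^{-y},\qquad Q=W^2-\la-\tfrac14 .
\end{gather*}
For $\psi=e^{-i\om t+im\phi}x^{-1/2}u(y)S(\theta)$, the radial part of \eqref{box} is $x^{-1/2}(\pr_y^2+Q)u$. Since $\pr_y=\mu\pr_\si$, $b=\mu^2\pr_\si\Theta$ and $c=W^2-(\pr_y\Theta)^2$, we have
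\begin{equation}\label{conj}
(\pr_y^2+Q)\big(\mu^{1/2}e^{i\Theta}\Psi\big)=\mu^{1/2}e^{i\Theta}P_\la\Psi ,
\end{equation}
which gives \eqref{P}.

Thus $\PP$ is a wave operator with smooth coefficients on $\R\times[0,1]\times\Sp$. The coefficient of $\pr_\tau^2$ is $a^2\sin^2\theta-4(1+a^2+2\si)(3-2\si)<0$, so the slices $\Sigma(\tau)\cong[0,1]\times\Sp$ are spacelike. Both boundaries are null and outflowing. By standard theory, smooth data on $\Sigma(0)$ and a smooth source give a unique smooth solution on $\tau\ge0$, which obeys the usual Sobolev estimates on bounded time intervals.

\subsection{The angular operator}

Fix $m$. For $|m|\le L\le\infty$, let $\Pi_L$ be the projection onto the spherical harmonics $Y_{\ell m}$ with $\ell\le L$. Let $A_L=\Pi_LA\Pi_L$, acting on the range of $\Pi_L$, and let $P_L$ be the corresponding truncation of $P$. For real $\om$ put
\[
\ep=\min(|\om|,|k|,1).
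\]
We call $(\om,m)$ \emph{critical} if $|a|>\frac12$, $m\ne0$ and $|k|<\frac1{100}$. In that case $|\om|\ge\frac13$ and $\ep=|k|$.

\begin{lemma}\label{l:ang}
Let $\om$ be real and let $\la$ be an eigenvalue of $A_L(\om)$. Then $\la\ge0$. If $\ep<\frac1{100}$ and $(\om,m)$ is not critical, then either $\la-4\om^2\ge\frac12$, or $m=0$ and $\la\le\om^2$. We call the second case the \emph{low mode}.

If $|a|>\frac12$ and $|m|$ is large, the lowest eigenvalue of $A(\om_m)$ is less than $4\om_m^2-\frac14$.
\end{lemma}
\begin{proof}
We have $A=-(\sin\theta)^{-1}\pr_\theta\sin\theta\,\pr_\theta+(m/\sin\theta-a\om\sin\theta)^2\ge0$. If $|\om|<\frac1{100}$, which covers the case $m=0$, the alternative follows from the min-max principle by comparison with $-\Delta_{\Sp}$.

Next let $\gamma=a^2/(1+a^2)$ and $A_0=-\Delta_{\Sp}-m^2$, whose lowest eigenvalue is $|m|$. Then
\[
A(\om_m)-4\om_m^2=\frac{1-4a^2}{(1+a^2)^2}\,m^2+A_0-\gamma^2m^2\cos^2\theta,\qquad 0\le m^2\cos^2\theta\le m^2\cot^2\theta\le A_0 .
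\]
This proves the last claim. If $|a|\le\frac12$, then $\gamma\le\frac15$ and the operator above is at least $\frac{24}{25}|m|$. For $m\ne0$ and $|k|<\frac1{100}$, it differs from $A(\om)-4\om^2$ by at most $|m|/20$ in norm. So $\la-4\om^2\ge\frac12$.
\end{proof}

\subsection{Outgoing solutions}\label{s:jost}

Consider the equation
\begin{equation}\label{U}
(Z\pr_Z)^2U+\big[(Z+2\om+\kappa/Z)^2-\la-\tfrac14\big]U=0 .
\end{equation}
It has an irregular singular point of rank one at infinity. By \cite[Ch.~7]{O}, it has a unique solution with an expansion $U\sim Z^{-1/2+2i\om}e^{iZ}(1+c_1Z^{-1}+\cdots)$ in $-\frac\pi2\le\arg Z\le\frac{3\pi}2$, and the expansion may be differentiated. The iteration that constructs $U$ converges locally uniformly in the parameters, so $U$ is entire in $(\log Z,\om,\kappa,\la)$.

Let $\om,k\ne0$ have arguments in $[0,\pi]$, and take $\kappa=k\om$. Then
\begin{equation}\label{jost}
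u_+=U(\om x),\qquad u_-=U(k/x)
\end{equation}
solve $u''+Qu=0$, where $'=\pr_y$. The function $\mu^{-1/2}e^{-i\Theta}u_-$ is smooth at $\si=0$, and $\mu^{-1/2}e^{-i\Theta}u_+$ is smooth at $\si=1$. We define
\[
\WW=u_-u_+'-u_-'u_+,\qquad G(y,\tilde y)=\WW^{-1}u_-(\min(y,\tilde y))\,u_+(\max(y,\tilde y)).
\]

Let $\Xi=\om x+2\om y-k/x$, so that $\Xi'=W$. For real parameters we rescale $u_\pm$ by constants so that
\[
u_+\sim|\om x|^{-1/2}e^{i\Xi}\quad(x\to\infty),\qquad u_-\sim|k/x|^{-1/2}e^{-i\Xi}\quad(x\to0).
\]
For bounded $\om$ these constants are bounded above and below. Complex conjugation changes the signs of $\om$ and $k$, so we may assume $\om>0$. Then $\Im(\bar u_+u_+')=1$ and $\Im(\bar u_-u_-')=-\operatorname{sgn}k$. Therefore
\begin{equation}\label{ab}
u_-=\alpha\bar u_++\beta u_+,\qquad \WW=2i\alpha,\qquad |\alpha|^2-|\beta|^2=\operatorname{sgn}k .
\end{equation}
Likewise, the coefficients of $u_+$ in the basis $\bar u_-,u_-$ have moduli $|\alpha|,|\beta|$. The superradiant case is $k<0$.

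\section{Main theorem}\label{s:main}

\subsection{Function spaces and energy norms}

We consider solutions of $\PP\Psi=0$ with data in $C^\infty(\Sigma(0))$. No vanishing is required at either boundary. Put
\[
\DD_s=\|\Psi\|_{H^s(\Sigma(0))}+\|\pr_\tau\Psi\|_{H^{s-1}(\Sigma(0))},
\]
where $\Sigma(\tau)$ carries the product metric of $[0,1]\times\Sp$. Define
\begin{align*}
\mathcal E_p(\tau)&=\int_{\Sigma(\tau)}\mu^{2-p}|\pr_\si\Psi|^2+|\pr_\tau\Psi|^2+|\nabla_{\Sp}\Psi|^2+|\Psi|^2,\\
\mathcal B_p(\tau)&=\int_{\Sigma(\tau)}\mu^{1-p}\big(|\mu\pr_\si\Psi|^2+|\pr_\tau\Psi|^2+|\nabla_{\Sp}\Psi|^2+|\Psi|^2\big).
\end{align*}
The energy $\mathcal E_2$ is non-degenerate at $\HH$. The quantity $\mathcal B_p$ is the bulk term of the $(r-M)^{-p}$ and $r^p$ hierarchies; in the notation of \cite{FGW}, $p=1-\alpha$ at $\HH$ and $p=3-\beta$ at $\II$. Finally, for $0<h\le1$, let
\[
w_h(\si)=(\si+h)^{-1/2}\log\big(2+\min(\si/h,1/\si)\big).
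\]

\subsection{Statement of the main theorem}

\begin{theorem}[Main theorem]\label{t:main}
Let $j\ge0$, and let $\Gamma$ be any product of copies of $\pr_\tau$ and of the rotation fields of $\Sp$. There are $C$ and $s$, depending only on $j$ and $\Gamma$, such that the following holds for all $|a|\le1$. Every solution of $\PP\Psi=0$ with smooth data satisfies, for $\tau\ge1$ and $0\le\si\le1$,
\begin{equation}\label{main1}
|\pr_\si^j\Gamma\Psi|\le C\DD_s\,\tau^{-1}(\mu+\tau^{-1})^{-j}\,w_{1/\tau}(\si).
\end{equation}
If $|a|\le\frac12$, or if $\Psi$ is axisymmetric, then
\begin{equation}\label{main2}
|\pr_\si^j\Gamma\Psi|\le C\DD_s\,\tau^{-1}(\mu+\tau^{-1})^{-j}.
\end{equation}
\end{theorem}
\begin{proof}
See Section \ref{s:decay}.
\end{proof}

\subsection{Applications: decay and blow-up}

\begin{corollary}[Boundedness and decay]\label{c:decay}
There is an $s$ such that for all $|a|\le1$ and $\tau\ge1$:
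\begin{enumerate}
\item $|r\psi|\les\DD_s\tau^{-1/2}$ on $r\ge1$, and $|r\psi|\les_{r_0}\DD_s\tau^{-1}$ on $r\ge r_0>1$;
\item $|r\psi|\les\DD_s\tau^{-1}$ on $r\ge1$ if $|a|\le\frac12$;
\item $\mathcal E_p(\tau)\les_p\DD_s^2\tau^{p-2}$ for $0<p\le2$, and $\int_1^\infty\mathcal B_p\,d\tau\les_p\DD_s^2$ for $0<p<2$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first two claims follow from Theorem \ref{t:main}, since $w_{1/\tau}\les\tau^{1/2}$ and $w_{1/\tau}\le\si^{-1/2}\log(2+1/\si)$. For the third, use $w_{1/\tau}^2\les(\mu+\tau^{-1})^{-1}\log^2(2+\mu\tau)$ and substitute $\zeta=\mu\tau$. This gives
\begin{gather*}
\DD_s^{-2}\mathcal E_p\les\tau^{p-2}\int_0^\infty\frac{\zeta^{2-p}\log^2(2+\zeta)}{(1+\zeta)^3}\,d\zeta+\frac{\log^3(2+\tau)}{\tau^2},\\
\DD_s^{-2}\mathcal B_p\les_p\tau^{\max(p,1)-3}\log^3(2+\tau).\qedhere
\end{gather*}
\end{proof}

Restricting \eqref{P} to $\si=0$ and $m=0$ shows that
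\[
H=\int_{\Sp}\Big(2(1+a^2)\pr_\si\Psi-2a^2\Psi-\big(12(1+a^2)-a^2\sin^2\theta\big)\pr_\tau\Psi\Big)\Big|_{\si=0}
\]
is independent of $\tau$. This is the conserved charge of Aretakis \cite{A15}. It is nonzero for an open dense set of data.

\begin{corollary}[Aretakis instability, and sharpness of $\tau^{-1}$]\label{c:aretakis}
For all $|a|\le1$, on $\HH$ and as $\tau\to\infty$,
\[
\int_{\Sp}\pr_\si\Psi=\frac H{2(1+a^2)}+O(\tau^{-1}),\qquad \int_{\Sp}\pr_\si^2\Psi=-\frac{H\tau}{2(1+a^2)^2}+O(\log\tau).
\]
If $H\ne0$, then $\liminf_{\tau\to\infty}\tau\sup_{\Sigma(\tau)}|r\psi|>0$.
\end{corollary}
\begin{proof}
We may replace $\Psi$ by its axisymmetric part, to which \eqref{main2} applies. The first formula follows from the conservation of $H$. For $m=0$, each of $b$, $c$ and $A+\Delta_{\Sp}$ is divisible by $\om$. Differentiating the equation in $\si$ at $\si=0$ therefore gives
\[
\frac d{d\tau}\int_{\Sp}\big(2(1+a^2)\pr_\si^2\Psi+R\big)=2\int_{\Sp}(\Psi-\pr_\si\Psi).
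\]
Here $R$ is a combination of the $\pr_\tau^i\pr_\si^j\Psi$ with $i,j\le1$, and so is bounded. This proves the second formula.

By \eqref{main2}, $|\pr_\si^2\Psi|\les\tau$. So for small fixed $\eta>0$ and large $\tau$, the values of $\int_{\Sp}\Psi$ at $\si=0$ and at $\si=\eta/\tau$ differ by at least $\eta|H|/(8\tau)$.
\end{proof}

\begin{theorem}[Azimuthal instability, and sharpness of $\tau^{-1/2}$]\label{t:sharp}
Let $\frac12<|a|\le1$. For an open dense set of data in $C^\infty$,
\[
\limsup_{\tau\to\infty}\tau^{1/2}\|\Psi(\tau,0,\cdot)\|_{L^2(\Sp)}>0,\qquad
\limsup_{\tau\to\infty}\tau^{-1/2}\|\pr_\si\Psi(\tau,0,\cdot)\|_{L^2(\Sp)}>0 .
\]
\end{theorem}
\begin{proof}
See Section \ref{s:sharp}.
\end{proof}

\section{Estimates for the Green's function}\label{s:green}

For real $\om,k\ne0$ and $\la\ge0$, let $N=2+|\om|+|k|+\la$. We write $X\preceq Y$ if $X\le CN^CY$, where $C$ depends at most on the number of derivatives involved. Define
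\begin{gather*}
V=|\om|e^y+|k|e^{-y},\qquad \varpi=(1+V)^{-1/2}\log(2+1/V),\\
\rho_H=\si+\min(|k|,1),\qquad \rho_I=1-\si+\min(|\om|,1),\qquad \rho=\rho_H\rho_I,\qquad z=\log(\rho_H/\rho_I).
\end{gather*}
A tilde denotes evaluation at a second point $\tilde y$. This section proves the following bound.

\begin{proposition}\label{p:green}
Let $\om,k\in\R\setminus\{0\}$ and $\la\ge0$. Then
\begin{equation}\label{G1}
|\WW|\succeq1,\qquad |G(y,\tilde y)|\preceq\varpi\tilde\varpi .
\end{equation}
If in addition $\nu\in[\frac12,\frac34]$ and $Q\le-\nu^2+5NV$ wherever $V\le1$, then
\begin{equation}\label{G2}
|G(y,\tilde y)|\preceq(1+V)^{-1/2}(1+\tilde V)^{-1/2}e^{-\nu|z-\tilde z|}.
\end{equation}
\end{proposition}

We first bound the amplification $|\beta/\alpha|$. We then bound solutions by their amplitudes, and combine the two estimates in Section \ref{s:greenproof}.

\subsection{The Whiting transform}

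Let $g=x^{-1/2}e^{-i\Xi}u_-$ and $K=xW=\om x^2+2\om x+k$. Then
\[
\pr_x(x^2\pr_xg)+2iK\pr_xg+i(\pr_xK)g-\la g=0 .
\]
Near $x=0$, $g$ is $e^{-2i\Xi}$ times a smooth function. So $g$ is bounded and $x^2\pr_xg+2iKg\to0$ as $x\to0$. In both applications below, $g=O(1/x)$ at infinity. Following \cite{TdC}, put
\[
f(\xi)=\int_0^\infty e^{2i\om\xi x}g(x)\,dx,\qquad \Im(\om\xi)>0 .
\]
Integration by parts produces no boundary terms, and gives
\begin{equation}\label{feq}
\pr_\xi\big(\xi(\xi-1)\pr_\xi f\big)-4i\om\xi\,\pr_\xi f+(4k\om\xi-2i\om-\la)f=0 .
\end{equation}
Hence $Y=(\xi-1)^{-2i\om}f$ solves
\begin{equation}\label{Yeq}
\pr_\xi\big(\xi(\xi-1)\pr_\xi Y\big)+\Big(\frac{4\om^2\xi}{\xi-1}+4k\om\xi-\la\Big)Y=0 .
\end{equation}

\begin{lemma}[Bound on amplification]\label{l:amp}
If $\om>0$, $k<0$ and $\la\ge0$, then
\[
|\beta|^2\le\pi\coth(4\pi\om)\Big(4\om+|k|+\frac\la{4\om}\Big)|\alpha|^2 .
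\]
\end{lemma}
\begin{proof}
\emph{Step 1: the singularities of $f$.} The function $f$ is holomorphic in $\Im\xi>0$, and by \eqref{feq} it continues across $\R\setminus\{0,1\}$. Since $g\in L^2$, its boundary values lie in $L^2(\R)$. The exponents of \eqref{feq} are $0,4i\om$ at $\xi=1$ and $0,0$ at $\xi=0$. So
\[
f=c_1f_1+c_2(\xi-1)^{4i\om}f_2\ \text{ near }1,\qquad f=f_3\log\xi+f_4\ \text{ near }0,
\]
with holomorphic $f_i$, with $f_1(1)=f_2(1)=1$, and with arguments in $[0,\pi]$. By \eqref{ab},
\[
g=\om^{-1/2}\big(\beta x^{-1}+\alpha x^{-1-4i\om}e^{-2i\om x}\big)+O(x^{-2}).
\]
As $\eta\downarrow0$ we therefore have
\begin{align*}
f(i\eta)&=-\om^{-1/2}\beta\log\eta+O(1),\\
f(1+i\eta)&=\text{const}+\om^{-1/2}\alpha\,\Gamma(-4i\om)(2\om\eta)^{4i\om}+o(1).
\end{align*}
Now $(i\eta)^{4i\om}=e^{-2\pi\om}\eta^{4i\om}$ and $|\Gamma(4i\om)|^2=\pi/(4\om\sinh4\pi\om)$. It follows that
\begin{equation}\label{c2}
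|f_3(0)|^2=\frac{|\beta|^2}\om,\qquad |c_2|^2=\frac{\pi e^{4\pi\om}}{4\om^2\sinh4\pi\om}|\alpha|^2 .
\end{equation}

\emph{Step 2: the half-line $\xi>1$.} Here \eqref{Yeq} has real coefficients, and its zeroth-order coefficient is negative for large $\xi$ because $k\om<0$. So it has a solution that is positive and increasing for large $\xi$. The solutions in $L^2(2,\infty)$ thus form a space of dimension at most one, which is closed under conjugation. Hence $Y$ is a multiple of a real solution, and $|c_1|=|c_2|$.

\emph{Step 3: the interval $0<\xi<1$.} Now take $Y=(1-\xi)^{-2i\om}f$, which also solves \eqref{Yeq}. In the variable $\zeta=\log(\xi/(1-\xi))$ the equation reads
\[
\pr_\zeta^2Y+\mathfrak qY=0,\qquad \mathfrak q=4\om^2\xi^2+\xi(1-\xi)(4|k|\om\xi+\la)>0 .
\]
The derivative $d\mathfrak q/d\xi$ is a concave quadratic which is positive for small $\xi>0$. So $\mathfrak q$ first increases, and then possibly decreases to its final value $4\om^2$.

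Let $E=|\pr_\zeta Y|^2+\mathfrak q|Y|^2$. Then $E$ is nondecreasing while $\mathfrak q$ increases, and $E/\mathfrak q$ is nondecreasing while $\mathfrak q$ decreases. Therefore
\[
E(-\infty)\le\frac{\sup\mathfrak q}{4\om^2}E(+\infty),\qquad \sup\mathfrak q\le4\om^2+|k|\om+\frac\la4 .
\]
By \eqref{c2}, $E(-\infty)=|\beta|^2/\om$. For $\xi<1$ we have $(\xi-1)^{4i\om}=e^{-4\pi\om}(1-\xi)^{4i\om}$. With Step 2 and \eqref{c2}, this gives
\[
E(+\infty)=8\om^2\big(|c_1|^2+e^{-8\pi\om}|c_2|^2\big)=4\pi\coth(4\pi\om)|\alpha|^2 .\qedhere
\]
\end{proof}

We also need mode stability in the upper half-plane. The argument is that of \cite{W,TdC}.

\begin{lemma}[Mode stability]\label{l:mode}
If $\Im\om>0$, $k=(1+a^2)\om-am$ and $\la$ is an eigenvalue of $A_L(\om)$, then $\WW\ne0$.
\end{lemma}
\begin{proof}
Pairing with an eigenvector gives $\la=\la_0-2am\om+a^2\om^2\la_1$ with $\la_0\ge0$ and $0\le\la_1\le1$. Suppose that $\WW=0$. Then $u_-$ is a multiple of $u_+$, so $g=O(1/x)$ at infinity. Also $g$ vanishes to infinite order at $0$, since $\Im k>0$. Thus $f$ is smooth on $[1,\infty)$, and it decreases rapidly together with its derivative.

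Since $\Re(-2i\om)>0$, we can multiply \eqref{Yeq} by $\bar Y/\om$ and integrate over $(1,\infty)$ without boundary terms. The imaginary part is
\[
\Im\om\int_1^\infty\Big[\frac{\xi(\xi-1)|\pr_\xi Y|^2+\la_0|Y|^2}{|\om|^2}+\Big(\frac{4\xi}{\xi-1}+4(1+a^2)\xi-a^2\la_1\Big)|Y|^2\Big]d\xi=0 .
\]
So $f=0$, and $g=0$ by injectivity of the Laplace transform. This is a contradiction.
\end{proof}

\subsection{Bounds in terms of amplitudes}

Assume $\om>0$. Let $y_+=\log(10N/\om)$ and $y_-=\log(|k|/(10N))$. Consider a function which solves $u''+Qu=0$ outside $(y_-,y_+)$. Its \emph{amplitudes} are its coefficients in the basis $\bar u_+,u_+$ on $y\ge y_+$, and in the basis $\bar u_-,u_-$ on $y\le y_-$.

\begin{lemma}\label{l:int}
Let $u''+Qu=c_0\delta_{\tilde y}$ with $\tilde y\in(y_-,y_+)$. Suppose that $c_0$ and the amplitudes of $u$ are bounded by $B$. Then $|u|\preceq B\varpi$ on $\R$, and $|u'|\preceq B$ on $[y_-,y_+]$.
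\end{lemma}
\begin{proof}
Outside $(y_-,y_+)$ we have $Q\approx V^2$ and $|Q'|+|Q''|\les Q$. In the variable $\zeta=\int Q^{1/2}dy$, the function $v=Q^{1/4}u$ solves $v_{\zeta\zeta}+(1+O(Q^{-1}))v=0$. Since $\int Q^{-1}d\zeta\les1$, Gronwall's inequality shows that on each of the two half-lines
\begin{equation}\label{LG}
V|u|^2+V^{-1}|u'|^2\approx\text{the sum of the squared moduli of the two amplitudes}.
\end{equation}
In particular $|u|+|u'|\preceq B$ at $y_\pm$.

On $[y_-,y_+]$ we may assume that $u$ is real. If $k>0$, then $W$ is positive and convex. If $k<0$, then $W$ is increasing. In both cases $Q$ decreases to a single minimum and then increases. Let $S=\sup_{[y_-,y_+]}|u'|$ and $E=u'^2+Qu^2$. Then $E'=Q'u^2$ away from $\tilde y$, and $E$ jumps by at most $2BS$ at $\tilde y$. Hence
\[
E\le\max E(y_\pm)+2BS\preceq B^2+BS .
\]
Here the term $BS$ carries an absolute constant. The function $u'-c_0\mathbf 1_{y>\tilde y}$ is $C^1$, with derivative $-Qu$. At an interior extremum of it we have $Qu=0$, and so $u'^2=E$. It follows that $S^2\preceq B^2+BS$, that is, $S\preceq B$.

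Finally, integrate $u'$ from the nearer endpoint. It lies at distance at most $\log(20N/V)$, and $V\le20N$. This gives $|u|\preceq B\varpi$.
\end{proof}

\subsection{Proof of Proposition \ref{p:green}}\label{s:greenproof}

We may assume $\om>0$. We will use that $u''+Qu=c_0\delta_{\tilde y}$ implies $|u|''\ge-Q|u|-|c_0|\delta_{\tilde y}$ as distributions.

\emph{Step 1: the Wronskian.} By \eqref{ab} we may assume $k<0$ and $|\alpha|\le1$. Then $1\le|\beta|\le\sqrt2$, so Lemma \ref{l:int} applies to $u_-$ with $B\les1$.

We claim that $\om\succeq1$. This is clear unless $\om\le\frac1{10}$ and $400|k|\om<1$. In that case, on the interval $[\log(20|k|),-\log(20\om)]$ we have $|W|\le\frac3{10}$ and $Q\le-(\frac25)^2$. At its endpoints $|u_-|\preceq1$. By the maximum principle, $|u_-|\preceq(|k|\om)^{1/5}$ at its midpoint, where
\[
1=|\Im(\bar u_-u_-')|\preceq(|k|\om)^{1/5}\le(N\om)^{1/5}.
\]
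This proves the claim. Lemma \ref{l:amp} now gives $1\le|\beta|^2\preceq|\alpha|^2$.

\emph{Step 2: proof of \eqref{G1}.} By Step 1 and \eqref{ab}, the amplitudes of $u_\pm/\WW$ are $\preceq1$. So $|u_\pm/\WW|\preceq\varpi$. If both points lie outside $(y_-,y_+)$, this and \eqref{LG} prove \eqref{G1}. Otherwise, by symmetry, let $\tilde y\in(y_-,y_+)$. The nonzero amplitudes of $G(\cdot,\tilde y)$ are $u_\pm(\tilde y)/\WW$, and $1\preceq\tilde\varpi$. So Lemma \ref{l:int} applies with $B\preceq\tilde\varpi$.

\emph{Step 3: proof of \eqref{G2}.} Let $j_-=\log(100N|k|)$ and $j_+=-\log(100N\om)$. If $j_+-j_-\le2$, then $|k|,\om,V\succeq1$ and \eqref{G2} follows from \eqref{G1}. Otherwise let $I=[j_-,j_+]$. On $I$ we have $V\le1$ and $\int_I5NV\le\frac1{10}$. Off the interior of $I$ we have $\varpi\preceq(1+V)^{-1/2}$. The point of $I$ nearest to $y$ is $z(y)+O(\log N)$, so it can replace $z$ in \eqref{G2}.

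Suppose that $u''+Qu=c_0\delta_{\tilde y}$ in the interior of $I$, and put
\[
u_0(y)=|u(j_-)|e^{-\nu(y-j_-)}+|u(j_+)|e^{-\nu(j_+-y)}+|c_0|e^{-\nu|y-\tilde y|}.
\]
The maximum principle for $-\pr_y^2+\nu^2$ gives
\[
|u(y)|\le u_0(y)+\int_Ie^{-\nu|y-\zeta|}\,5NV(\zeta)|u(\zeta)|\,d\zeta .
\]
Since $u_0(\zeta)\le e^{\nu|y-\zeta|}u_0(y)$, we can absorb the integral and obtain
\begin{equation}\label{max}
|u|\le2u_0\quad\text{on }I .
\end{equation}

If $y,\tilde y\le j_-$ or $y,\tilde y\ge j_+$, then \eqref{G2} follows from \eqref{G1}. Next let $y\le j_-$ and $\tilde y\ge j_+$. The functions $v_1=G(y,\cdot)$ and $v_2=G(\cdot,\tilde y)$ solve the homogeneous equation in the interior of $I$, and the definition of $G$ gives
\[
G(y,\tilde y)=v_1'v_2-v_1v_2' .
\]
By \eqref{G1} and \eqref{max}, within distance $1$ of the midpoint of $I$ we have
\[
|v_1|\preceq(1+V(y))^{-1/2}e^{-\nu|I|/2},\qquad |v_2|\preceq(1+V(\tilde y))^{-1/2}e^{-\nu|I|/2}.
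\]
By the equation, their derivatives obey the same bounds. This proves \eqref{G2} whenever neither point is interior to $I$. Applying \eqref{max} to $G(\cdot,\tilde y)$ extends \eqref{G2} to $y\in I$ for such $\tilde y$. By symmetry, we now have the required bounds for $G(j_\pm,\tilde y)$ when $\tilde y$ is interior to $I$. A last application of \eqref{max}, with $c_0=1$, covers the case of two interior points. \qed

\section{Resolvent estimates}\label{s:res}

In this section $\om$ is real and is not a threshold. Define
\[
w=\begin{cases}w_{|k|}&\text{if $(\om,m)$ is critical},\\1&\text{otherwise}.\end{cases}
\]
Then $w\gtrsim1$, $|\pr_\si\log w|\les1/\rho$ and $\rho\gtrsim\mu+\ep$. Let $F$ be smooth on $\R\times[0,1]\times\Sp$ and supported in $0\le\tau\le1$. Write $F_m$ for its $m$-th azimuthal component, and $\hat F=\int e^{i\om\tau}F_m\,d\tau$. Our goal is the following estimate.

\begin{proposition}\label{p:res}
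The equation $P_L(\om)\hat\Psi_L=\Pi_L\hat F$ has a unique solution that is smooth on $[0,1]\times\Sp$, and it depends smoothly on $\om$. For all $i,j,n$ there are $C$ and $s$, independent of $a,m,L$, such that
\begin{equation}\label{res}
\|\pr_\om^n\pr_\si^j\hat\Psi_L(\om,\si)\|_{H^i(\Sp)}\le\frac{C\|F\|_{C^s}}{(1+|\om|+|m|)^i}\,\rho^{-j}w\cdot
\begin{cases}\rho^{-1},&n=0,\\ \ep^{-n},&n\ge1.\end{cases}
\end{equation}
Moreover, $\hat\Psi_L\to\hat\Psi:=\hat\Psi_\infty$ as $L\to\infty$, for each $\om$.
\end{proposition}

We first treat a single eigenvalue $\la$ of $A_L(\om)$, and then sum. For a positive weight $v$ on $[0,1]$, put
\[
\|\Psi\|_{J,v}=\max_{j\le J}\,\sup_{[0,1]}\,v^{-1}\rho^j|\pr_\si^j\Psi| .
\]

\subsection{Regularity up to the boundaries}

\begin{lemma}\label{l:reg}
The operator $P_\la$ is a bijection of $C^\infty([0,1])$. Its inverse has an integral kernel $\mathcal G$ with respect to $d\tilde\si$, and $|\mathcal G(\si,\tilde\si)|=(\mu\tilde\mu)^{-1/2}|G(y,\tilde y)|$. Moreover,
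\begin{equation}\label{reg}
\|\Psi\|_{J,w}\preceq\|\Psi\|_{0,w}+\|P_\la\Psi\|_{J,w}.
\end{equation}
\end{lemma}
\begin{proof}
If $\Psi$ is smooth and $u=\mu^{1/2}e^{i\Theta}\Psi$, then the Wronskian of $u$ and $u_\pm$ tends to zero as $y\to\pm\infty$. By \eqref{conj}, $u$ is then given by Green's formula. This proves injectivity and identifies the kernel.

For surjectivity, note that $b(0)=-k$ and $b(1)=\om$ are nonzero. So the Taylor coefficients of a solution at each endpoint can be found recursively. By Borel's lemma, we may therefore assume that the source vanishes to infinite order at both endpoints. Green's formula then gives, near each endpoint, a multiple of the smooth homogeneous solution plus a function vanishing to infinite order.

We prove \eqref{reg} on $[0,\frac12]$; the other half is the same with $\om$ in place of $k$. Let $f=P_\la\Psi$ and $\si_1=\eta\min(|k|,1)/N^2$, with $\eta$ small depending on $J$. On $[\si_1,\frac12]$ we have $\rho\preceq\mu$. Written in the variable $y$, the equation there has leading coefficient $1$, and its other coefficients and their derivatives are $\preceq1$. So \eqref{reg} follows by interpolation on $y$-intervals of length $N^{-C}$.

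On $[0,\si_1]$ the weight $w$ is comparable to a constant, $\rho\approx\min(|k|,1)$, $|b|\ge|k|/2$ and $\si|\pr_\si b|\les|b|$. Differentiating the equation $j$ times gives
\[
\pr_\si\big(\mu^{2j+2}e^{2i\Theta}\pr_\si^{j+1}\Psi\big)=\mu^{2j}e^{2i\Theta}g_j,\qquad g_j=\pr_\si^jf+\sum_{i\le j}c_{ij}\pr_\si^i\Psi ,
\]
where the $c_{ij}$ are polynomials with coefficients $O(N^2)$. Integrate from $0$, and integrate by parts once using $e^{2i\Theta}=\mu^2(2ib)^{-1}\pr_\si e^{2i\Theta}$. With suprema over $[0,\si_1]$, we get
\[
|k|\sup|\pr_\si^{j+1}\Psi|\les\sup|g_j|+\si_1\sup|\pr_\si g_j| .
\]
On the right, $\pr_\si^{j+1}\Psi$ appears with coefficient $O(\si_1N^2)=O(\eta|k|)$ and can be absorbed. Induction on $j$ completes the proof.
\end{proof}

\subsection{Estimates for a single eigenvalue}

\begin{lemma}\label{l:scalar}
Let $\la$ be an eigenvalue of $A_L(\om)$, and let $\Psi=P_\la^{-1}f$. Then
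\begin{gather}
\ep\|\Psi\|_{J,w}\preceq\|f\|_{J,w/\rho},\label{S1}\\
\|\Psi\|_{J,w/\rho}+\|\pr_\si\Psi\|_{J,w/\rho}\preceq\|f\|_{C^{J+2}}.\label{S2}
\end{gather}
\end{lemma}
\begin{proof}
\emph{Step 1: kernel bounds.} We have $\mu(1+V)=\mu+|\om|\si^2+|k|(1-\si)^2\gtrsim\rho$. If $(\om,m)$ is critical, then $\rho\approx\si+|k|$ and $1/V\les1+\min(\si/|k|,1/\si)$. So \eqref{G1} gives
\begin{equation}\label{K1}
|\mathcal G|\preceq w\tilde w\qquad\text{(critical case)}.
\end{equation}
Suppose that $(\om,m)$ is not critical, and set $\nu=\frac12$ for the low mode and $\nu=\frac34$ otherwise. Then \eqref{G2} holds, for one of three reasons.
\begin{itemize}
\item If $\ep\ge\frac1{100}$, then $V\gtrsim1$ and $z$ is bounded, so \eqref{G2} follows from \eqref{G1}.
\item If $\la-4\om^2\ge\frac12$, then $Q\le-\frac34+4|\om|V+V^2$.
\item For the low mode, $|k|\ge|\om|$. So $|W|\le2V$ and $Q\le-\frac14+4V^2$.
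\end{itemize}
By Lemma \ref{l:ang} these cases are exhaustive. Since $|\pr_\si\log\rho|\le\pr_\si z$, we deduce
\begin{equation}\label{K2}
|\mathcal G|\preceq\tilde\rho^{-1}e^{-(\nu-1/2)|z-\tilde z|}\qquad\text{(non-critical case)}.
\end{equation}

\emph{Step 2: proof of \eqref{S1}.} We have $\int\rho^{-2}d\si\les1/\ep$. In the critical case,
\[
\int_0^1\frac{w^2}\rho\,d\si\les\int_0^\infty\frac{\log^2(2+\si/|k|)}{(\si+|k|)^2}\,d\si\les\frac1\ep .
\]
So \eqref{K1} and \eqref{K2} prove \eqref{S1} for $J=0$. The general case follows from \eqref{reg} and $\rho\gtrsim\ep$.

\emph{Step 3: proof of \eqref{S2}.} Note that $\int w\,d\si\les1$ and $d\si/\rho\le dz$. Except for the low mode, \eqref{K1} and \eqref{K2} thus give $\|\Psi\|_{0,w}\preceq\sup|f|$. Then \eqref{reg} gives $\|\Psi\|_{J+1,w}\preceq\|f\|_{C^{J+1}}$, which implies \eqref{S2}.

For the low mode, $b$, $c$ and $\la$ are $O(\ep)$, and
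\[
\pr_\si(\mu^2/\rho_H)=(1-\si)^2(1-k^2/\rho_H^2)-2\mu\si/\rho_H .
\]
Put $v=\ep/\rho+\rho^{1/2}$. It follows that $\|P_\la\log\rho_H-(1-\si)\|_{J+1,v}\les1$, and in the same way $\|P_\la\log\rho_I-\si\|_{J+1,v}\les1$. Hence
\[
\Psi_1=\Psi-f(0)\log\rho_H-f(1)\log\rho_I
\]
satisfies $\|P_\la\Psi_1\|_{J+1,v}\les\|f\|_{C^{J+2}}$. Since $\int v\rho^{-1}d\si\les1$, the bounds \eqref{K2} and \eqref{reg} give $\|\Psi_1\|_{J+1,1}\preceq\|f\|_{C^{J+2}}$. The two logarithmic terms satisfy \eqref{S2} by inspection.
\end{proof}

\subsection{Proof of Proposition \ref{p:res}}

Let $\Lambda=2+|\om|+|m|$. Let $S_\ell$ be an orthonormal eigenbasis of $A_L(\om)$ with increasing eigenvalues $\la_\ell$, $\ell\ge|m|$. The operator $A_L+\Delta_{\Sp}$ has norm $O_i(\Lambda^2)$ on $H^i(\Sp)$, uniformly in $L$. Hence $\la_\ell=\ell(\ell+1)+O(\Lambda^2)$. For every even $i$ and every $f$ in the range of $\Pi_L$, it also follows that
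\[
\|S_\ell\|_{H^i}\les\Lambda^{C_i}(1+\ell)^i,\qquad |\langle f,S_\ell\rangle|\les\Lambda^{C_i}(1+\ell)^{-i}\|f\|_{H^i}.
\]
The weights $w$ and $\rho$ do not depend on $\ell$. So we can sum Lemmas \ref{l:reg} and \ref{l:scalar} over $\ell$. We find that $P_L$ is bijective on smooth functions, and that \eqref{S1} and \eqref{S2} hold for $P_L^{-1}$ on $H^i(\Sp)$-valued functions, with a loss of finitely many angular derivatives and powers of $\Lambda$. These losses are absorbed by taking $s$ large. In particular, \eqref{S2} proves \eqref{res} for $n=0$.

The bounds are locally uniform in $\om$ away from the thresholds, and $P_L$ is a quadratic polynomial in $\om$. By the resolvent identity, $\hat\Psi_L$ is smooth in $\om$, and
\[
P_L\,\pr_\om^n\hat\Psi_L=\Pi_L\pr_\om^n\hat F-n(\pr_\om P_L)\pr_\om^{n-1}\hat\Psi_L-\tbinom n2(\pr_\om^2P_L)\pr_\om^{n-2}\hat\Psi_L .
\]
The operators $\pr_\om P_L$ and $\pr_\om^2P_L$ contain at most one $\si$-derivative, and their coefficients are $O(\Lambda)$. By \eqref{S2} and induction on $n$, the right-hand side is therefore $O(\ep^{1-n})$ in the norms $\|\cdot\|_{J,w/\rho}$. Then \eqref{S1} shows that $\pr_\om^n\hat\Psi_L$ is $O(\ep^{-n})$ in the norms $\|\cdot\|_{J,w}$. This is \eqref{res}.

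Finally,
\[
P_L(\hat\Psi_L-\Pi_L\hat\Psi)=-a^2\om^2\,\Pi_L\sin^2\theta\,(1-\Pi_L)\hat\Psi\to0\quad\text{in }C^\infty .
\]
By the uniform bounds on $P_L^{-1}$, this gives $\hat\Psi_L\to\hat\Psi$. \qed

\section{Proof of the main theorem}\label{s:proof}

Let $F$ be as in Section \ref{s:res}, and let $\Psi$ be the smooth solution of $\PP\Psi=F$ that vanishes for $\tau\le0$. We first express $\Psi$ through the resolvent, then prove decay, and finally prove sharpness.

\subsection{Representation of the solution}

\begin{proposition}\label{p:rep}
For $0<\si<1$ and every $m$,
\[
\Psi_m=\frac1{2\pi}\int_\R e^{-i\om\tau}\hat\Psi(\om)\,d\om .
\]
\end{proposition}

We use the minimum modulus theorem \cite[Ch.~I, Thm.~11]{L} in the following form. Let $f$ be holomorphic in $|\zeta|\le10e$ with $f(0)=1$. Then in $|\zeta|\le5$, outside a family of discs whose radii sum to at most $\frac15$, we have $\log|f|\ge-C\log\max|f|$ with an absolute constant $C$.

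\begin{proof}
The statement is qualitative, so constants may depend on all fixed quantities.

\emph{Step 1: reductions.} By \eqref{res}, the integral defines a smooth solution with source $F_m$ in the open exterior. Since $\tau<t$, the function $\Psi_m$ vanishes for $t<0$. By uniqueness for the Cauchy problem, it suffices to show that the integral also vanishes for $t<0$.

By Proposition \ref{p:res} and dominated convergence, we may replace $\hat\Psi$ by $\hat\Psi_L$ with $L<\infty$. For fixed $\si\in(0,1)$, \eqref{K1} and \eqref{K2} give $\int|\mathcal G|\,d\tilde\si\preceq C_\si\log(2/\ep)$, which is locally integrable in $\om$. By dominated convergence again, we may also assume that $F$ is compactly supported in $0<\si<1$.

Put $f=\mu^{1/2}e^{i\Theta}\Pi_L\hat F$. Up to a factor independent of $\om$, this is the Fourier transform in $t$ of a test function supported in $t>0$. So $f$ is entire in $\om$ and rapidly decreasing in $\Im\om\ge0$. Let $u=\mu^{1/2}e^{i\Theta}\hat\Psi_L$. We must show that $\int e^{-i\om t}u(\om,y)\,d\om=0$ for $t<0$ and fixed $y$.

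\emph{Step 2: holomorphic extension.} The solutions \eqref{jost} are entire in $\la$, so we may substitute the matrix $A_L(\om)$ for $\la$ by a Cauchy integral. Then
\[
u(\om,y)=\int G\big(y,\tilde y;\om,A_L(\om)\big)f(\om,\tilde y)\,d\tilde y .
\]
The determinant $d(\om)=\det\WW(\om,A_L(\om))$ is the product of the Wronskians over the eigenvalues. By Lemma \ref{l:mode} and Proposition \ref{p:green}, it has no zeros in $\Im\om\ge0$ away from the thresholds. So $u$ is holomorphic in $\Im\om>0$, and continuous up to $\R\setminus\{0,\om_m\}$.

\emph{Step 3: the thresholds.} Let $\om_*\in\{0,\om_m\}$ and write $\om=\om_*+e^\zeta$. By \eqref{jost}, both $d$ and $d\cdot u$ extend holomorphically to a half-strip $\Re\zeta<-C$, $|\Im\zeta|<30$.

The solution $U$ of \eqref{U} and its derivative are bounded on $|Z|=1$ for bounded $\arg Z$ and bounded parameters. The coefficients of \eqref{U} are bounded on $|\kappa|/C\le|Z|\le C$. For $x$ in a compact subset of $(0,\infty)$, the points $\om x$ and $k/x$ lie in this annulus and have modulus $\gtrsim|\om-\om_*|$. Gronwall's inequality in $\log Z$ therefore gives
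\[
|d|+|d\cdot u|\le C|\om-\om_*|^{-C}\quad\text{on the half-strip}.
\]
For real $\zeta$, \eqref{G1} gives $|d|\ge1/C$.

Apply the minimum modulus theorem to $d$ on discs centered at $\zeta=-n$, for large $n$. Some segment $\{\Re\zeta=\zeta_n,\ 0\le\Im\zeta\le\pi\}$ with $|\zeta_n+n|\le1$ avoids the exceptional discs. Hence $|u|\le C|\om-\om_*|^{-C}$ on a sequence of semicircles shrinking to $\om_*$.

On the real axis near $\om_*$, $u$ is bounded by \eqref{res}. For $\eta>0$, apply the maximum principle to
\[
u\,\exp\big(-\eta\,(-i(\om-\om_*))^{-1/2}\big)
\]
on the half-annuli bounded by these semicircles and by a fixed one. Let $n\to\infty$ and then $\eta\to0$. This shows that $u$ is bounded near $\om_*$ in $\Im\om\ge0$.

\emph{Step 4: large frequencies.} For $\Im\om>0$, $u$ decays faster than exponentially as $y\to\pm\infty$, and it solves $u''+(W^2-\frac14-A_L)u=f$. Write $W=\om p-am/x$, where $p=(r^2+a^2)/x\ge\max(4,1/x)$. Pairing the equation with $u$ in $L^2(\R\times\Sp)$ gives
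\[
\Im\frac{\langle f,u\rangle}\om=\Im\om\int\Big[\frac{|u'|^2+\frac14|u|^2+|\nabla_{\Sp}u|^2}{|\om|^2}+\Big(p^2-a^2\sin^2\theta-\frac{a^2m^2}{|\om|^2x^2}\Big)|u|^2\Big].
\]
For $|\om|\ge2|m|+1$ the last coefficient is positive, so $\|u\|_{H^1}\les|\om|\,\|f\|_{L^2}/\Im\om$. With Steps 2 and 3, this yields
\[
|u(\om,y)|\le C(1+|\om|)^{-2}(1+1/\Im\om)\qquad\text{for }\Im\om>0 .
\]

\emph{Step 5: conclusion.} The function $v(t)=\frac1{2\pi}\int_{\Im\om=\eta}e^{-i\om t}u\,d\om$ is independent of $\eta>0$. Letting $\eta\to\infty$ shows that $v=0$ for $t<0$. Taking $\eta=1/(1+t)$ shows that $|v|\le C(1+t)$ for $t\ge0$. So $v$ is tempered, and its Fourier transform is the distributional limit of $u(\cdot+i\eta)$ as $\eta\downarrow0$. By Steps 2 and 3 this convergence holds almost everywhere and locally boundedly. The limit is therefore $u|_\R$, and $\int_\R e^{-i\om t}u\,d\om=2\pi v(t)$ vanishes for $t<0$.
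\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:decay}

Multiply the given solution by a cutoff in $\tau$ that vanishes near $\tau=0$ and equals $1$ for $\tau\ge\frac12$. The product is a forward solution with a source $F$ as above, and $\|F\|_{C^s}\les\DD_{s+4}$. Since $\pr_\tau$ commutes with $\PP$, we may assume that $\Gamma$ contains only rotations. By continuity, we may assume $0<\si<1$.

Fix $m$, fix a point $(\si,\theta,\varphi)$, and let $X(\tau)=\pr_\si^j\Gamma\Psi_m$. Put
\[
B_h=(\mu+h)^{-j}w_h(\si)
\]
in general, and $B_h=(\mu+h)^{-j}$ if $|a|\le\frac12$ or $m=0$. By Propositions \ref{p:res} and \ref{p:rep} and the Sobolev inequality on $\Sp$, the Fourier transform $\hat X$ is bounded and rapidly decreasing. For $n\ge1$ it satisfies
\begin{equation}\label{Xhat}
|\pr_\om^n\hat X|\les\DD_s(1+|m|)^{-2}(1+|\om|)^{-2}\ep^{-n}B_\ep .
\end{equation}

We use that $X$ vanishes at negative times to gain cancellation at the thresholds. Fix $\tau\ge1$, let $n=j+2$, and put
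\[
\mathfrak m(\om)=e^{-i\om\tau}\big(1-e^{2i\om\tau}\big)^n\big(1-e^{2i(\om-\om_m)\tau}\big)^n=\sum_{l=0}^{2n}c_le^{-i\om\tau_l},\qquad\tau_l=(1-2l)\tau .
\]
Here $c_0=1$, $|c_l|\le4^n$ and $|\mathfrak m|\les(\ep\tau)^n$. Since $X(\tau_l)=0$ for $l\ge1$,
\[
\tau X(\tau)=\sum_lc_l\tau_lX(\tau_l)=\frac i{2\pi}\int(\pr_\om\mathfrak m)\hat X\,d\om=\frac1{2\pi i}\int\mathfrak m\,\pr_\om\hat X\,d\om .
\]
The integration by parts is valid because $\mathfrak m$ vanishes at the thresholds.

Take a partition of unity $\chi_h$ on $\R\setminus\{0,\om_m\}$, indexed by $h=1,\frac12,\frac14,\dots$, with $\ep\approx h$ on the support of $\chi_h$ and $|\pr_\om^i\chi_h|\les h^{-i}$. For $h<1$ the support has measure $O(h)$. If $h\tau\le1$, we use $|\mathfrak m|\les(h\tau)^n$. If $h\tau>1$, we integrate by parts $n$ times in each exponential, using $|\tau_l|\ge\tau$. By \eqref{Xhat},
\[
\tau|X(\tau)|\les\DD_s(1+|m|)^{-2}\sum_h\min\Big(h\tau,\frac1{h\tau}\Big)^nB_h .
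\]
From the definition of $w_h$ we have $B_h\les\max(h\tau,1/(h\tau))^{j+1}B_{1/\tau}$. The sum is therefore $O(B_{1/\tau})$. Summing over $m$ proves \eqref{main1} and \eqref{main2}. \qed

\subsection{Proof of Theorem \ref{t:sharp}}\label{s:sharp}

For $j=0,1$, consider the set of data for which
\begin{equation}\label{little}
\|\pr_\si^j\Psi(\tau,0,\cdot)\|_{L^2(\Sp)}=o(\tau^{j-1/2}).
\end{equation}
It is a linear subspace, and it is closed by \eqref{main1}. A proper closed subspace is nowhere dense, so it suffices to find one solution that violates \eqref{little} for each $j$. A forward solution with source $F$ solves the homogeneous equation for $\tau\ge1$, so we may look among these.

\emph{Step 1: a lower bound in frequency.} By Lemma \ref{l:ang}, we can choose $m$ with $\om_m>0$ such that the lowest eigenvalue $\la(\om)$ of $A(\om)$ satisfies
\[
4\om_m^2-\la(\om_m)-\tfrac14>0 .
\]
This eigenvalue is simple, so it has a unit eigenfunction $S(\om)$ that is continuous in $\om$. For small $k>0$ we have $W\ge2\om$, so $Q$ has a positive lower bound independent of $k$. Since $Q$ has a single minimum, $\log Q$ has bounded total variation on $[y_-,y_+]$. The energy $E=|u_-'|^2+Q|u_-|^2$ satisfies $|(\log E)'|\le|(\log Q)'|$. With \eqref{LG}, this gives $|\alpha|\les1$.

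Take $F=\chi(\tau)e^{-i\om_m\tau}F_0(\si)S(\om_m)$, where $\chi,F_0\in C_c^\infty((0,1))$ and $\int\chi=1$. Let $\Phi=\langle\hat\Psi,S(\om)\rangle$. Green's formula gives
\[
|\Phi(\om,0)|=\frac{k^{-1/2}}{2|\alpha|}\,\Big|\int_0^1u_+\,\mu^{-1/2}e^{i\Theta}\langle\hat F,S(\om)\rangle\,d\si\Big| .
\]
By \eqref{jost}, $u_+$ converges locally uniformly to a nonzero solution as $k\downarrow0$. So we can choose $F_0$ such that the integral has a nonzero limit. At $\si=0$ the equation reads
\[
2ik\,\pr_\si\Phi=(2ik-2i\om+12\om k-\la)\Phi ,
\]
and the coefficient on the right stays away from zero. Thus, for small $k>0$,
\begin{equation}\label{lower}
\|\pr_\si^j\hat\Psi(\om,0)\|_{L^2(\Sp)}\gtrsim k^{-j-1/2},\qquad j=0,1 .
\end{equation}

\emph{Step 2: return to physical space.} For small $h>0$ and $\xi\in[1,2]$, let
\[
v_h(\xi)=h^{j+1/2}\,\pr_\si^j\hat\Psi(\om_m+h\xi,0).
\]
By \eqref{res} with $n=1$ and integration in $\om$, the $v_h$ are bounded in $C^1([1,2];H^1(\Sp))$. So they are precompact in $C([1,2];L^2(\Sp))$.

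Let $\eta\in C_c^\infty((1,2))$ and $\check\eta(\zeta)=\int e^{i\zeta\xi}\eta(\xi)\,d\xi$. Proposition \ref{p:rep}, in the limit $\si\to0$, gives
\[
\int\eta\,v_h\,d\xi=h^{j+1/2}\int_0^\infty\check\eta(h\tau)\,e^{i\om_m\tau}\,\pr_\si^j\Psi(\tau,0,\cdot)\,d\tau .
\]
If \eqref{little} held, the right-hand side would tend to zero as $h\to0$, by dominated convergence in the variable $h\tau$. Precompactness would then force $v_h\to0$ uniformly, which contradicts \eqref{lower}. \qed

\end{document}
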